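\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Mc{\mathcal M}
\newcommand\Ac{\mathcal A}
\newcommand\di{\partial}
\newcommand\dist{\operatorname{dist}}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\II{\mathrm{II}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\begin{center}
{\bf\LARGE Proper minimal surfaces of given conformal types\\[1mm] in Riemannian manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{quote}
{\small
\noindent{\bf Abstract}\ \ Let $X$ be a Riemannian manifold of dimension $n\ge3$ with an exhaustion function whose Hessian has eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ satisfying $\lambda_2+\lambda_3>0$. We show that every conformal minimal immersion of a compact bordered Riemann surface into $X$ is a limit of proper conformal minimal immersions of its interior. Consequently, every bordered Riemann surface is a properly immersed minimal surface in every Cartan--Hadamard manifold, every conformally compact manifold, and the interior of every compact manifold with strictly mean convex boundary, in all dimensions $n\ge 3$. We prove a parallel result for superminimal surfaces in self-dual Einstein four-manifolds. The main tool is a Riemann--Hilbert method which works for an arbitrary smooth metric.

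\smallskip
\noindent{\bf Keywords}\ \ minimal surface, proper immersion, Cartan--Hadamard manifold, mean convexity, Riemann--Hilbert problem, superminimal surface

\smallskip
\noindent{\bf MSC (2020):} Primary 53A10, 53C42. Secondary 53C28, 58E20, 32E30.}
\end{quote}

\section{Introduction}

A conformal immersion of a Riemann surface into a Riemannian manifold $(X,g)$ is minimal exactly when it is harmonic. Which Riemann surfaces admit proper maps of this kind? For domains in $\R^n$, the Weierstrass representation turns this question into one of complex analysis. Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c and L\'opez proved that every bordered Riemann surface occurs in every convex domain of $\R^n$ \cite{ADFL15} and in every minimally convex domain of $\R^3$ \cite{ADFL19}; see \cite{AFL21} for higher dimensions. Forstneri\v c \cite{F} obtained the same conclusion for the hyperbolic space $H^4$ by means of Legendrian curves in its twistor space, and he asked about other self-dual Einstein metrics on the ball.

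All these results depend on a description of the surfaces by holomorphic data, which a general metric does not provide. Variational methods give proper minimal surfaces in hyperbolic spaces (Anderson \cite{An}), and minimal discs in Cartan--Hadamard manifolds subject to further curvature conditions (Ripoll and Tomi \cite{RT}). They do not allow one to prescribe the conformal type. In this paper we prescribe it for arbitrary smooth metrics, under a weak convexity assumption.

By a {\em bordered Riemann surface} we mean the interior $M$ of a compact connected Riemann surface $\overline M$ with nonempty smooth boundary $bM$. These are the open Riemann surfaces of finite topological type without punctures. For a smooth function on $X$ we denote by $\lambda_1\ge\lambda_2\ge\dots\ge\lambda_n$ the eigenvalues of its Hessian. Our main result, proved in Sect.\ \ref{sec:proof}, is the following.

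\begin{theorem}\label{th:main}
Let $X$ be a Riemannian manifold of dimension $n\ge3$, and let $\rho:X\to\R$ be a smooth exhaustion function such that
\begin{equation}\label{eq:cond}
\lambda_2+\lambda_3>0
\end{equation}
on the set $\{\rho>c\}$ for some $c\in\R$. Let $M$ be a bordered Riemann surface. Then every smooth conformal minimal immersion $f:\overline M\to X$ with $\rho\circ f>c$ on $bM$ is a limit, uniformly on compacts in $M$, of proper conformal minimal immersions $M\to X$. These may be chosen to have the same jets as $f$, of a given order, on a given finite subset of $M$.
\end{theorem}

By the interlacing of eigenvalues, \eqref{eq:cond} says that every tangent hyperplane contains a $2$-plane on which the Hessian has positive trace. It follows from mean convexity, $\lambda_2+\dots+\lambda_n>0$. For $n\ge4$ it is much weaker than minimal convexity, $\lambda_{n-1}+\lambda_n>0$. Theorem \ref{th:main} is thus a Riemannian counterpart of the theorem of Drinovec Drnov\v sek and Forstneri\v c \cite{DF} on proper holomorphic curves in manifolds with an exhaustion whose Levi form has two positive eigenvalues.

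Condition \eqref{eq:cond} cannot be relaxed to $\lambda_2+\lambda_3\ge0$, nor to $\lambda_1+\lambda_2>0$. On $Y\times\R$ with $Y$ compact, the square of the height function has eigenvalues $2,0,\dots,0$. The height of a proper minimal surface is harmonic and tends to $\pm\infty$ along each end. This is impossible near a boundary circle, since the circular means of a harmonic function on an annulus of finite modulus are bounded.

\begin{corollary}\label{cor:main}
Every bordered Riemann surface admits a proper conformal minimal immersion into each of the following manifolds of dimension $n\ge3$:
\begin{enumerate}[\rm (a)]
\item a Cartan--Hadamard manifold;
\item a complete noncompact manifold of positive sectional curvature;
\item a smoothly bounded mean convex domain in $\R^n$;
\item a conformally compact manifold (of class $C^2$);
\item the interior of a compact manifold with nonempty boundary whose two largest principal curvatures have positive sum at every boundary point.
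\end{enumerate}
In cases {\rm (a)--(c)}, the approximation statement holds for every smooth conformal minimal immersion $f:\overline M\to X$. In a Cartan--Hadamard manifold of curvature $\le-1$, an open Riemann surface of finite topological type admits a proper conformal minimal immersion if and only if it has no punctures.
\end{corollary}

We also treat superminimal surfaces, with the conventions of \cite[Sects.\ 1, 3]{F}. The next result is proved in Sect.\ \ref{sec:super}.

\begin{theorem}\label{th:super}
Let $X$ be an oriented Einstein four-manifold with nonzero scalar curvature and $W^+=0$ (resp.\ $W^-=0$). If \eqref{eq:cond} is replaced by $\lambda_3+\lambda_4>0$, then Theorem \ref{th:main} holds for superminimal immersions of positive (resp.\ negative) spin, in both the hypothesis and the conclusion.
\end{theorem}

Hence every conformally compact self-dual Einstein four-manifold contains proper superminimal surfaces of all bordered conformal types. For complete self-dual Einstein metrics on the ball with nonpositive sectional curvature and negative scalar curvature, the full analogue of \cite[Theorem 1.2]{F} holds. This includes Biquard's deformations \cite{Bi} of the hyperbolic metric when they are small, and it answers the question in \cite[Sect.\ 1]{F} for these metrics.

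We now describe the proof. The scheme of lifting the boundary through the level sets of $\rho$ by attaching small discs is taken from \cite{DF,ADFL19,F}, and the passage over critical points follows an idea from \cite{F03}. The scheme requires a Riemann--Hilbert deformation with discs whose size does not depend on the surface being deformed. We supply this in Theorem \ref{th:RH}. In a parallel frame, the minimal surface equation becomes a $\bar\di$-equation for a null vector, coupled with an ordinary differential equation. We insert into the null vector an oscillating term of the kind used in $\R^3$ by Alarc\'on and Forstneri\v c \cite{AF15}. The resulting system is solved in a thin boundary layer with a weighted Cauchy kernel, in the manner of \cite{BA}, so that the perturbation decays exponentially towards the interior. It can then be cut off. The very small error created by the cutoff is removed in Sect.\ \ref{sec:corr} with the help of H\"ormander's weighted estimates \cite{Ho}.

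We leave one problem open. For a conformally compact self-dual Einstein metric on the ball with no sign condition on the sectional curvature, Theorem \ref{th:super} applies to surfaces whose boundary lies near infinity. Can all superminimal surfaces be approximated by proper ones?

\section{Correcting approximate minimal surfaces}\label{sec:corr}

In this section we show that a sufficiently accurate approximate minimal surface is close to an exact one, even if it oscillates rapidly near the boundary.

We realise $\overline M$ as a domain with real analytic boundary in an open Riemann surface $R$, and fix a holomorphic immersion $\zeta:R\to\C$ (see \cite{GN}). A neighbourhood of each boundary curve is identified conformally with $\{z=x+iy: x\in\R/2\pi\mathbb Z,\ |y|<y_0\}$, where $M$ corresponds to $y>0$. We set $y=y_0$ on the rest of $M$ and write $M_t=M\cup\{y>-t\}$. Norms of maps are computed in a fixed embedding of $X$ into a Euclidean space.

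A finite set $P\subset M$ and an integer $k\ge2$ are fixed throughout. One map {\em interpolates} another if they have the same $k$-jets on $P$. We denote by $\Mc$ the set of conformal minimal immersions into $X$ defined on open neighbourhoods of $\overline M$.

Let $1\le b_N\le N$ be a sequence. A quantity depending on $N$ is {\em moderate} if it is $O((Ne^{b_N})^m)$ for some $m$, and {\em negligible} if it is $O((Ne^{b_N})^{-m})$ for every $m$.

\begin{proposition}\label{prop:corr}
Let $h_N:\overline M_{3/N}\to X$ be smooth immersions with images in a fixed compact set and with second fundamental forms $\II_N$. Assume that, for some constants $C,\beta>0$:
\begin{enumerate}[\rm (a)]
\item each norm $\|h_N\|_{C^j}$ grows at most polynomially in $N$, and $|dh_N(v)|\ge|v|/C$;
\item $|dh_N|^2(1+|\II_N|^2)\le C(1+b_NN^2e^{-\beta Ny})$;
\item the tension field and the Hopf differential of $h_N$ are negligible in the sup norm, and they vanish on a fixed neighbourhood of $P$.
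\end{enumerate}
Then for large $N$ there is $f_N\in\Mc$ which interpolates $h_N$ and whose distance from $h_N$ in $C^k(\overline M)$ is negligible.
\end{proposition}

\begin{proof}
We drop the index $N$. By (a) and the interpolation inequalities, the quantities in (c) are negligible in every norm $C^j(\overline M_{2/N})$. So the mean curvature of $h$ is negligible, and $h^*g$ differs negligibly from a conformal metric $\gamma|d\zeta|^2$.

Let $\nu$ be the normal bundle of $h$. For a small section $v$ of $\nu$, transport the mean curvature vector of $\exp_hv$ back to $h$, project it to $\nu$, and multiply it by $\gamma$. Call the result $\mathcal H(v)$. If the $C^1$ norm of $v$ is less than a suitable negative power of $N$, then $\mathcal H(v)=0$ means that $\exp_hv$ is minimal. We have
\[
\mathcal H(v)=\mathcal H(0)+Lv+L'v+Q(v),\qquad L=\nabla_1\nabla_1+\nabla_2\nabla_2+V.
\]
Here $\nabla_1,\nabla_2$ are the normal covariant derivatives in the coordinates $\Re\zeta,\Im\zeta$, and $V$ is the symmetric potential of the Jacobi operator. The term $\mathcal H(0)$ and the coefficients of the second order operator $L'$ are negligible and vanish near $P$. The remainder $Q$ is at least quadratic in the $2$-jet of $v$, with polynomial bounds in $N$.

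\smallskip
{\em Step 1: a right inverse of $L$.} Choose a smooth convex nonincreasing function $\sigma$ of $y$ which equals $-y$ for $y\le y_0/2$ and is constant near $y_0$. Put $W=1+bN^2e^{\beta N\sigma}$. Then $\log W$ is subharmonic. By (b) and the Ricci equation, $V$ and the curvature $\Theta=[\nabla_\zeta,\nabla_{\bar\zeta}]$ of $\nu$ are $O(W)$. Let $\ell=k+4$, let $\varpi$ be a holomorphic function on $R$ with simple zeros exactly on $P$, and set
\[
\Phi=K\bigl(|\zeta|^2+be^{\beta N\sigma}\bigr)+\ell\log|\varpi|^2 ,
\]
where $K$ is a large constant. Off $P$ we have $\Phi_{\zeta\bar\zeta}\ge c_0KW$ for large $N$, with $c_0>0$ independent of $N$ and $K$. The first term of $\Phi$ is $O(b)$ on $M_{3/N}$.

For a section $u$ of $\nu\otimes\C$ with compact support in $M_{3/N}\setminus P$, and for $D=\nabla_\zeta$ or $D=\nabla_{\bar\zeta}$, H\"ormander's inequality reads
\[
\int|Du|^2e^\Phi\ge\int(\Phi_{\zeta\bar\zeta}-|\Theta|)|u|^2e^\Phi .
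\]
(Conjugate $D$ by $e^{\Phi/2}$ and compute the commutator with the adjoint.) Apply it to $\nabla_{\bar\zeta}u$ with the weight $\Phi$, and then to $u$ with the weight $\Phi+\log W$. For large $K$ this gives
\[
\int|\nabla_\zeta\nabla_{\bar\zeta}u|^2e^\Phi\ge(c_0K/2)^2\int W^2|u|^2e^\Phi .
\]
Since $L=4\nabla_\zeta\nabla_{\bar\zeta}+O(W)$, we can fix $K$ so that $\int|Lu|^2e^\Phi\ge\int|u|^2e^\Phi$. The operator $L$ is formally self-adjoint. By duality, $Lv=s$ therefore has a solution on $M_{3/N}\setminus P$, depending linearly on $s$, with $\int|v|^2e^{-\Phi}\le\int|s|^2e^{-\Phi}$. The factor $|\varpi|^{-2\ell}$ in $e^{-\Phi}$ allows us to cut off test sections near $P$, so the equation holds across $P$ as well.

Fix $0<\alpha<1$, and let $\mathcal Y$ be the space of sections $s\in C^{\ell,\alpha}(\overline M_{2/N},\nu)$ with $s=O(|\varpi|^\ell)$. Extend $s$ linearly to $M_{3/N}$, solve $Lv=s$ there, and use interior Schauder estimates. Extension and Schauder estimates cost only powers of $N$. We obtain a right inverse $G:\mathcal Y\to C^{\ell+2,\alpha}(\overline M_{2/N},\nu)$ of moderate norm. Finiteness of the weighted integral forces $Gs=O(|\varpi|^\ell)$.

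\smallskip
{\em Step 2: a minimal immersion.} We have $Q(Gs)=O(|\varpi|^{2\ell-4})$, so $Q(Gs)\in\mathcal Y$. The map $s\mapsto-\mathcal H(0)-L'Gs-Q(Gs)$ is then a contraction of a ball of negligible radius in $\mathcal Y$. Its fixed point gives a minimal immersion $f'=\exp_hGs$ of $M_{2/N}$.

\smallskip
{\em Step 3: the conformal structure.} The Beltrami coefficient $\mu$ of $f'^*g$ is negligible in $C^{\ell+1,\alpha}$ and is $O(|\varpi|^{\ell-1})$. Cut it off outside $M_{3/(2N)}$. On a fixed smoothly bounded neighbourhood of $\overline M$, the Neumann series built from a right inverse of $\di_{\bar\zeta}$ gives a solution of $Z_{\bar\zeta}=\mu Z_\zeta$ with $Z-\zeta$ negligible in $C^{\ell+1}$. The $(\ell-1)$-jets of $Z-\zeta$ on $P$ are holomorphic, so they are the jets of a negligible holomorphic function $p$.

Both $Z$ and $\zeta+p$ are immersions. Hence $Z\circ\iota=\zeta+p$ defines a map $\iota:M_{1/N}\to M_{3/(2N)}$ which is negligibly close to the identity and interpolates it. The immersion $f_N=f'\circ\iota$ is conformal and minimal, hence smooth, and it has the required properties.
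\end{proof}

\section{The Riemann--Hilbert method in a Riemannian manifold}\label{sec:RH}

In this section we deform a minimal surface so that its boundary winds along prescribed small discs. It is essential that the constants $r_0$ and $C$ below do not depend on the surface.

\begin{theorem}\label{th:RH}
For every compact set $L\subset X$ and every $\kappa_0>0$ there are $r_0,C>0$ with the following property. Let $f\in\Mc$, and let $I\subset bM$ be a finite union of disjoint closed arcs with $f(I)\subset L$. Let $e_1,e_2,e_3$ be smooth orthonormal vector fields along $f|_I$, and let $\kappa:I\to\C$ be smooth with $|\kappa|\le\kappa_0$. Let $s=t^2\le r_0$, where $t\ge0$ is a smooth function on $bM$ supported in the interior of $I$. Put $\theta=e_1-ie_2$ and
\[
D(x,w)=\exp_{f(x)}\bigl(s\Re(w\theta)+s^2\Re(\kappa w^2)e_3\bigr),\qquad x\in bM,\ |w|\le1 .
\]
Given $\epsilon>0$ and a compact set $K\subset M$, there are $N\in\mathbb N$, a layer $\{0\le y\le\delta\}$ disjoint from $K$ with $\delta<\epsilon$, and a map $\tilde f\in\Mc$ interpolating $f$ such that:
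\begin{enumerate}[\rm (i)]
\item $\tilde f$ is $\epsilon$-close to $f$ in $C^k$ on the complement of the layer in $\overline M$;
\item $\dist\bigl(\tilde f(z),D(x,e^{2iNz})\bigr)\le Cs(x)^3+\epsilon$ for all $z=x+iy$ in the layer.
\end{enumerate}
\end{theorem}

\begin{proof}
The letter $C$ denotes constants depending only on $X$, $L$ and $\kappa_0$. Constants denoted $C'$ may depend on $f$ and the data, but not on $N$. The symbol $o(1)$ refers to uniform convergence as $N\to\infty$. We treat each boundary curve separately, with the same $N$, on the strip
\[
\Sigma=\{x\in\R,\ -4/N\le y\le\delta+1/N\},\qquad\delta=N^{-2/3}.
\]
We write $w=e^{2iNz}$ and $E=e^{-Ny}$, so that $|w|=E^2$ and $E\le e^4$. The bracket $\langle\cdot,\cdot\rangle$ is the complex bilinear product on $\C^n$.

\smallskip
{\em Step 1: the equations in a parallel frame.} Let $\vartheta$ and $\omega$ be the solder form and the connection form on the orthonormal frame bundle of $X$. They satisfy $d\vartheta=-\omega\wedge\vartheta$ and $d\omega+\omega\wedge\omega=R_u(\vartheta,\vartheta)$ at a frame $u$. Choose a frame $u_0$ along $f$ which is parallel along the line $y=0$ and along all vertical lines. Then $u_0(z+2\pi)=u_0(z)H$ for a constant $H\in O(n)$. All vector and matrix valued functions below are equivariant with respect to $H$, so the maps to $X$ that we construct are $2\pi$-periodic.

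Put $\phi_0=\vartheta(\di_zu_0)$ and $a_0=\omega(\di_xu_0)$. The vector $\phi_0$ is null and nonzero. Given $\phi:\Sigma\to\C^n$, write $p=2\Re\phi$ and $q=-2\Im\phi$. Define a frame $u$ and a function $a$ with values in $\mathfrak{so}(n)$ by the ordinary differential equations
\begin{equation}\label{eq:ODE}
\vartheta(\di_yu)=q,\quad\omega(\di_yu)=0,\quad\di_ya=R_u(q,p),\qquad(u,a)=(u_0,a_0)\ \text{ on }y=\delta .
\end{equation}
We look for a null vector $\phi$ satisfying
\begin{equation}\label{eq:PDE}
\di_{\bar z}\phi+\tfrac12a\phi=0 .
\end{equation}
The real and imaginary parts of this equation are
\begin{equation}\label{eq:parts}
\di_xp+\di_yq+ap=0,\qquad\di_yp=\di_xq+aq .
\end{equation}
Since $f$ is harmonic, $(\phi_0,u_0,a_0)$ solves \eqref{eq:ODE} and \eqref{eq:PDE}.

\smallskip
{\em Step 2: an oscillating null vector.} By means of $u_0(x,0)$ we regard the $e_j$ as functions of $x$ with values in $\R^n$. The null lines orthogonal to a given null vector form a complex hypersurface in the null quadric. So, after an arbitrarily small generic rotation of the $e_j$ on each arc, we have $\langle\phi_0,\theta\rangle\ne0$ on $I$. Over $I$ choose a smooth function $\gamma$ with $\gamma^2\langle\phi_0,\theta\rangle=-2i$, and define $B_1,B_2\in\mathfrak{so}(n,\C)$ by
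\[
B_1\xi=\langle\xi,e_3\rangle\theta-\langle\xi,\theta\rangle e_3,\qquad
B_2\xi=\kappa\bigl(\langle\xi,\bar\theta\rangle e_3-\langle\xi,e_3\rangle\bar\theta\bigr).
\]
Then $B_1\theta=0$, $B_1^2\xi=-\langle\xi,\theta\rangle\theta$ and $B_2\theta=2\kappa e_3$. Set
\begin{align*}
\psi_1&=\exp\bigl(\sqrt N\,t\gamma e^{iNz}B_1\bigr)\phi_0=\phi_0+\sqrt N\,t\gamma e^{iNz}B_1\phi_0+iNsw\theta,\\
\psi&=\exp(swB_2)\psi_1 ,
\end{align*}
with $\psi=\phi_0$ away from $I$. The vector $\psi$ is null, and $\langle\psi_1,\theta\rangle=\langle\phi_0,\theta\rangle\neq0$. With $\Lambda=1+NsE^2$, it follows that $\Lambda/C'\le|\psi|\le C'\Lambda$. Moreover,
\begin{gather}
|\psi-\phi_0|\le CNsE^2+C'\sqrt N E,\label{eq:psi1}\\
|\psi-iNsw(\theta+2s\kappa we_3)|\le CNs^3E^2+C'(1+\sqrt NE).\label{eq:psi2}
\end{gather}

Let $\eta=\di_{\bar z}\psi+\frac12a_0\psi$. The operator $\di_{\bar z}$ annihilates $e^{iNz}$, and $\phi_0$ solves \eqref{eq:PDE}. Hence
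\[
|\eta|\le C'(\sqrt NE+NtE^2+E^2\Lambda)\le C'\sqrt NE\Lambda .
\]
Since $\langle\eta,\psi\rangle=0$, the matrix $B_0\in\mathfrak{so}(n,\C)$ given by $B_0\xi=(\langle\xi,\bar\psi\rangle\eta-\langle\xi,\eta\rangle\bar\psi)/|\psi|^2$ satisfies
\[
B_0\psi=\eta,\qquad|B_0|\le C'\sqrt NE .
\]

\smallskip
{\em Step 3: solution of the equations.} We seek $\phi=e^A\psi$ with $A$ in the convex set $\Ac$ of continuous equivariant maps $\Sigma\to\mathfrak{so}(n,\C)$ satisfying $|A|\le e^{-4}E/10$. Such a $\phi$ is null. We have $e^{-A}\di_{\bar z}e^A=\Xi(A)\di_{\bar z}A$, where $\Xi(A)=(1-e^{-\operatorname{ad}A})/\operatorname{ad}A$ has a bounded inverse. Therefore \eqref{eq:PDE} follows from
\begin{equation}\label{eq:A}
\di_{\bar z}A=S(A):=\Xi(A)^{-1}\Bigl(\tfrac12\bigl(a_0-e^{-A}ae^A\bigr)-B_0\Bigr),
\end{equation}
where $a$ is determined by $\phi$ through \eqref{eq:ODE}.

For $A\in\Ac$, the bound \eqref{eq:psi1} also holds for $\phi-\phi_0$. So the curve in $X$ traced by $u(x,\cdot)$ has length at most $Cs(x)+o(1)$. If $r_0$ is small and $N$ is large, it exists on the whole interval, and it stays in a fixed compact neighbourhood of $L$ whenever $s(x)>0$. Gronwall's inequality gives
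\begin{equation}\label{eq:u}
|u-u_0|\le C'E .
\end{equation}
Since $R_u(q,p)$ is quadratic in $\phi$ and Lipschitz in $u$, we get $|\di_y(a-a_0)|\le CN^2s^2E^4+C'NE$. Integrating this and inserting it into \eqref{eq:A} gives
\begin{equation}\label{eq:S}
|S(A)|\le CNs(x)^2E^4+C'\sqrt NE .
\end{equation}

Let $z^*$ be the reflection of $z$ in the line $y=-5/N$, and put $Y=y+5/N$. Define
\[
TS(z)=\frac1\pi\int_\Sigma e^{iN(z-z')}\,\frac{z'-z'^*}{(z-z')(z-z'^*)}\,S(z')\,dx'dy' .
\]
This is a right inverse of $\di_{\bar z}$ on $\Sigma$, and it commutes with real translations. The exponential factor has modulus $E(y)/E(y')$. The modulus $\mathsf k=2Y'/(|z-z'||z-z'^*|)$ of the fraction satisfies
\[
\int_\R\mathsf k\,dx'\le C\Bigl(1+\log^+\frac{Y'}{|y-y'|}\Bigr),\qquad
\int_{|x-x'|>N^{-1/2}}\mathsf k\,dx'\le4Y'\sqrt N .
\]
The first bound gives $\int_\Sigma\mathsf k\le C\delta$ and $\int_\Sigma\mathsf k\,NE(y')^3\le C$. By the second bound, the region $|x-x'|>N^{-1/2}$ contributes $O(N^{-1/2})$ to the last integral. Since $s$ is uniformly continuous and $\delta\sqrt N\to0$, we conclude from \eqref{eq:S} that
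\begin{equation}\label{eq:TS}
|TS(A)|\le\bigl(Cs(x)^2+o(1)\bigr)E .
\end{equation}

Thus $A\mapsto TS(A)$ maps $\Ac$ into itself if $r_0$ is small and $N$ is large. This map is continuous. Its image is equicontinuous, as for the Cauchy transform of bounded functions. Schauder's theorem gives a fixed point $A$, which solves \eqref{eq:A} and satisfies the bound \eqref{eq:TS}.

\smallskip
{\em Step 4: passage to an exact minimal surface.} In this paragraph, derivatives and H\"older norms are taken on discs of fixed size in the variable $Nz$. By the explicit formulas, all derivatives of $\psi$ are $O(\Lambda)$ and those of $\eta$ are $O(\sqrt N\Lambda)$, so those of $B_0/N$ are bounded. As $S(A)/N$ is bounded, interior estimates for $\bar\di$ bound $A$ in $C^{0,\alpha}$. Suppose that $A$ is bounded in $C^{j,\alpha}$. Then the $C^{j,\alpha}$ norm of $\phi/N$ is at most $C'(N^{-1}+E)$, a function whose integral in the variable $Ny$ is bounded. By \eqref{eq:ODE} and Gronwall's inequality, $u$ and $a/N$ are bounded in $C^{j,\alpha}$, and hence so is $S(A)/N$. So $A$ is bounded in $C^{j+1,\alpha}$ on a slightly smaller strip. By induction, all derivatives of $A$, $u$ and $a/N$ are bounded for $-3/N\le y\le\delta$, uniformly in $N$.

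We return to the variable $z$ and set $d=\vartheta(\di_xu)-p$ and $d'=\omega(\di_xu)-a$. The structure equations, together with \eqref{eq:ODE} and the second equation in \eqref{eq:parts}, give
\[
\di_yd=d'q,\qquad\di_yd'=R_u(q,d).
\]
On $y=\delta$ we have $d'=0$ and $|d|\le C'Ne^{-N^{1/3}}$. Since $\int|q|\,dy\le C'$, the last bound holds for $d$ and $d'$ everywhere. They are therefore negligible for the sequence $b_N=N^{1/4}$, and by interpolation so are their derivatives. Let $h$ be the projection of $u$ to $X$. In the frame $u$ we have $\di_zh=\phi+d/2$. By the first equation in \eqref{eq:parts}, the tension field of $h$ is $\di_xd+ad+d'(p+d)$. So the Hopf differential and the tension field of $h$ are negligible.

For $\delta/2\le y\le\delta$, the difference between $h$ and $f$ is negligible with all its derivatives, by \eqref{eq:u} and interpolation. Using a cutoff function there, we get an immersion $h_N:\overline M_{3/N}\to X$ equal to $h$ for $y\le\delta/2$ and to $f$ for $y\ge\delta$. It satisfies conditions (a) and (c) of Proposition \ref{prop:corr}.

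To check (b), note that $|dh_N|\le C'N$ and $|\nabla dh_N|\le C'N|dh_N|$. So the left side of (b) is at most $C'N^2$ everywhere. Where $E\le N^{-6}$, interpolation in the variable $Nz$ and \eqref{eq:u} show that the derivatives of $h_N-f$ up to order two are $O(N^2E^{1/2})=o(1)$. There the left side of (b) is at most $C'$. Where $E\ge N^{-6}$ we have $N^2\le b_NN^2E^{1/24}$. So (b) holds with $\beta=1/24$. Let $\tilde f=f_N$ be given by Proposition \ref{prop:corr}. It interpolates $f$ and satisfies (i) for large $N$.

\smallskip
{\em Step 5: the position of the surface.} By \eqref{eq:psi2} and \eqref{eq:TS},
\[
\int_\delta^yq\,dy'=s\Re(w\theta)+s^2\Re(\kappa w^2)e_3+\mathcal E,\qquad|\mathcal E|\le Cs^3+o(1).
\]
The curve $h(x,\cdot)$ has velocity $q$ in a parallel frame. Its initial frame $u_0(x,\delta)$ is within $o(1)$ of $u_0(x,0)$, and its length $l$ is at most $Cs+o(1)$. In normal coordinates, a parallel frame along a curve of length $l$ from the origin differs from a constant frame by $O(l^2)$. Hence $h(x,y)$ lies within $O(l^3)$ of the image of $\int_\delta^yq\,dy'$ under the exponential map at the initial point. This proves (ii).
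\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We call a function {\em admissible} at a point if its Hessian satisfies \eqref{eq:cond} there. This condition is open, and it is preserved when a positive semidefinite form is added to the Hessian. For a compact set $K\subset M$ we denote by $K^c$ the closure of $\overline M\setminus K$.

After increasing $c$ slightly and making a small perturbation of $\rho$ in the fine $C^2$ topology, we may assume the following. The function $\rho$ is admissible on $\{\rho\ge c\}$, it is a Morse function with distinct critical values, and near each critical point it is a quadratic polynomial in normal coordinates. The theorem will be deduced from two lemmas.

\begin{lemma}\label{lem:lift}
Let $\tau$ be a smooth exhaustion function on $X$ which is admissible and has no critical points on $\{a\le\tau\le b\}$. Let $f\in\Mc$, and let $K\subset M$ be a compact set with $\tau\circ f>a$ on $K^c$. Then $f$ can be approximated in $C^k(K)$ by maps $\tilde f\in\Mc$ which interpolate $f$ and satisfy $\tau\circ\tilde f>a$ on $K^c$ and $\tau\circ\tilde f>b$ on $bM$.
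\end{lemma}

\begin{lemma}\label{lem:crit}
For $\tau=\rho$, the conclusion of Lemma \ref{lem:lift} holds for all $c\le a<b$, even if there are critical values in $[a,b]$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}]
Extend $f$ smoothly across $bM$. The tension field and the Hopf differential of the extension vanish to infinite order on $bM$. Proposition \ref{prop:corr} with $b_N=1$ therefore gives $f_1\in\Mc$ close to $f$ and interpolating it.

Choose $c=c_1<c_2<\cdots$ tending to $\infty$. Suppose that $f_j\in\Mc$ satisfies $\rho\circ f_j>c_j$ on $bM$. Choose a compact set $K_j\subset M$ so large that $\rho\circ f_j>c_j$ on $K_j^c$, and so that the sets $K_j$ form an exhaustion of $M$. Lemma \ref{lem:crit} gives $f_{j+1}\in\Mc$, interpolating $f_j$ and as close to it in $C^k(K_j)$ as we wish, with $\rho\circ f_{j+1}>c_j$ on $K_j^c$ and $\rho\circ f_{j+1}>c_{j+1}$ on $bM$. If the approximations are close enough, the sequence converges in $C^k$ on compacts to a conformal minimal immersion $\tilde f:M\to X$ with $\rho\circ\tilde f>c_j-1$ on $K_{j+1}\setminus K_j$ for all $j$. This map is proper, it interpolates $f$, and it is close to $f$ on the arbitrarily large set $K_1$.
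\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lift}]
Choose $b'>b$ such that the hypotheses on $\tau$ hold on a compact neighbourhood $L$ of $L_0=\{a\le\tau\le b'\}$. By compactness there are $d,c_*,\kappa_0>0$ with the following property. Every ball of radius $3d$ centred in $L_0$ lies in $L$ and carries smooth orthonormal fields $e_1,e_2,e_3$ such that
\[
e_3=\frac{\nabla\tau}{|\nabla\tau|},\qquad\Hess\tau(\theta,\bar\theta)\ge8c_*,\qquad|\kappa|\le\kappa_0\ \text{ for }\ \kappa=-\frac{\Hess\tau(\theta,\theta)}{4|\nabla\tau|}.
\]
Here $\Hess\tau(\theta,\bar\theta)$ is the trace of the Hessian on the span of $e_1,e_2$. With these data, the terms containing $w^2$ cancel in Taylor's formula, and
\[
\tau(D(x,w))=\tau(f(x))+\tfrac14s^2|w|^2\Hess\tau(\theta,\bar\theta)+O(s^3).
\]
Apply Theorem \ref{th:RH} with $s\le r$ on arcs, each of which is mapped into one of these balls. If $r$ is small, we obtain for any $\epsilon>0$ a map $\tilde f$ with
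\begin{equation}\label{eq:gain}
\begin{gathered}
\tau\circ\tilde f\ge\tau\circ f+c_*s^2-\epsilon\quad\text{and}\quad\dist(\tilde f,f)<d\quad\text{on }bM,\\
\tau\circ\tilde f\ge\min_{bM}\tau\circ f-Cr^3-\epsilon\quad\text{in the layer}.
\end{gathered}
\end{equation}
The bound on $r$ and the constant $C$ do not depend on $f$. Fix $r$ so small that also $c_*r^2<b'-b$ and $2Cr^3<\min_{K^c}\tau\circ f-a$.

Cover $bM$ by the interiors of finitely many closed arcs whose images under $f$ have diameter less than $d$. We arrange that they form two families, each consisting of disjoint arcs. Discard the arcs on which $\tau\circ f>b'$ throughout. Perform the above deformation on the first family and then on the second. The first deformation moves $bM$ by less than $d$, so the second is still possible. Choose the two functions $s$ so that at each point of $bM$ with $\tau\circ f\le b'$ at least one of them equals $r$.

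As long as $\min_{bM}\tau\circ f\le b$, this double step raises the minimum by at least $c_*r^2-2\epsilon$. So the minimum exceeds $b$ after a number of steps which is bounded in advance. If $\epsilon$ is small, the last inequality in \eqref{eq:gain} and Theorem \ref{th:RH}(i) preserve the condition $\tau\circ\tilde f>a$ on $K^c$ and give the approximation on $K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crit}]
We may increase $a$ slightly, and after each step we may enlarge $K$ and raise $a$. In view of Lemma \ref{lem:lift}, it therefore suffices to cross one critical value. We normalise it to be $0$, and assume that $a<0$ and that $[a,0)$ contains no critical values. In normal coordinates $(\xi',\xi'')$ at the critical point we have
\[
\rho=Q_+(\xi'')-Q_-(\xi')
\]
with positive definite forms $Q_\pm$. Since \eqref{eq:cond} implies $\lambda_2>0$, there are at least two variables $\xi''$.

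Given small $\epsilon,\eta>0$, choose $0<t_0<t_1<\eta$ and a smooth concave function $m$ on $[0,\infty)$ such that
\[
m(t)=t\ \ (t\le t_0),\qquad m'(t)<1\ \ (t>t_0),\qquad m(t)=t_1\ \ (t\ge\eta),\qquad t|m''(t)|\le\epsilon .
\]
One takes for $m'$ a slowly decreasing function of $\log t$. Let $\chi(\xi'')$ be a fixed cutoff function with small support, equal to $1$ near $0$. Put
\[
\tau=\rho+t_1-\chi(\xi'')\bigl(t_1-m(Q_-(\xi'))\bigr)
\]
in the chart, and $\tau=\rho+t_1$ elsewhere. Then $0\le\tau-\rho\le\eta$ and $|d(\tau-\rho)|=O(\sqrt\eta)$. Since $m'\ge0$, the Hessian of $\tau-\rho$ is bounded below by $-C(\epsilon+\sqrt\eta)g$. For small $\epsilon$ and $\eta$ we thus have the following.
\begin{itemize}
\item $\tau$ is admissible on $\{0\le\tau\le2\eta\}$. Its critical points there form the set $F=\{\xi''=0,\ Q_-(\xi')\le t_0\}$, on which $\tau=0$.
\item $\tau>0$ on $\{\rho>-t_0/2\}\setminus F$.
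\end{itemize}
To see the second claim, note that $\tau\ge\rho+t_0$ outside the support of $\chi$ and wherever $Q_-\ge t_0$. At the remaining points, either $\chi=1$ and $\tau=Q_+(\xi'')$, or $\chi<1$ and $\tau\ge\rho>0$.

By Lemma \ref{lem:lift} we may assume that the curves $\Gamma=f(bM)$ lie in $\{\rho>-t_0/2\}$. Then $\tau>0$ on $\Gamma\setminus F$, and $\tau=Q_+(\xi'')$ near $\Gamma\cap F$. Let $\tilde\tau$ be the composition of $\tau$ with a compactly supported diffeomorphism, close to the identity, which equals the translation $\xi''\mapsto\xi''-v$ near $F$. The projection of $\Gamma$ to the $\xi''$-space has measure zero. So $\tilde\tau>0$ on $\Gamma$ for almost all small $v$.

Now apply Lemma \ref{lem:lift} to $\tilde\tau$, with a larger set $K$, a small positive lower level, and the upper level $2\eta$. For small $\eta$ and $v$, the inequality $\tilde\tau>0$ implies $\rho>a$, and $\tilde\tau>2\eta$ implies $\rho>0$. So the boundary has crossed the critical level.
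\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
There is a small conformal minimal disc through every point of $X$ (see \cite{GS}). Composing a disc in $\{\rho>c\}$ with a small multiple of $\zeta$ gives a map to which Theorem \ref{th:main} applies. It remains to find $\rho$.

In (a) we take the squared distance from a point, and in (b) the strictly convex exhaustion of Greene and Wu \cite{GW}. In (c) there is an exhaustion with $\lambda_2+\dots+\lambda_n>0$, by Harvey and Lawson \cite{HL} (see \cite[Sect.\ 1]{ADFL19} for unbounded domains). These functions are admissible everywhere. In (d), write $g=\sigma^{-2}\bar g$ with a boundary defining function $\sigma$. Then $\rho=1/\sigma$ satisfies $\Hess\rho=\rho\,(|d\sigma|_{\bar g}^2\,g+O(\sigma))$, which is positive definite near infinity. In (e) we take $\rho=-\log\dist(\cdot,bX)$ near the boundary.

The obstruction at punctures is elementary. If the curvature is $\le-1$ and $r$ is the distance from a point, then $\Delta\cosh r\ge2\cosh r$ on minimal surfaces. So $1/\cosh r$ is a positive superharmonic function on them, and such a function cannot tend to $0$ at a puncture.
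\end{proof}

\section{Proof of Theorem \ref{th:super}}\label{sec:super}

Let $\pi:Z\to X$ be the twistor bundle of the relevant spin. We use three known results. Here $A^j$ denotes the maps of class $C^j$ which are holomorphic in the interior.
\begin{enumerate}[\rm (A)]
\item $Z$ is a complex contact threefold, and $d\pi$ maps each contact plane isomorphically onto the tangent space of $X$. The conformal superminimal immersions of the given spin are exactly the projections of holomorphic Legendrian immersions (\cite{Br,Fr}; see \cite[Sect.\ 3]{F}).
\item A Legendrian immersion $\overline M\to Z$ of class $A^4$ can be approximated in $C^2$ by interpolating holomorphic Legendrian immersions of neighbourhoods of $\overline M$ \cite[Theorem 1.2]{FM}.
\item A holomorphic Legendrian immersion of an open Riemann surface $R$ extends to a holomorphic immersion of a neighbourhood of $R\times\{0\}$ in $R\times\C^2_{(Y,S)}$ which pulls the contact structure back to $\ker(dS-Yd\zeta)$ \cite[Theorem 1.1]{AF19}.
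\end{enumerate}
We fix a Riemannian metric on $Z$ and write $\tau$ also for $\tau\circ\pi$.

\begin{lemma}\label{lem:Leg}
Assume that $d\tau\ne0$ and $\lambda_3+\lambda_4>0$ on a compact set $L\subset X$. There are $d,c_*,r_0,C>0$ with the following property. Let $F$ be a holomorphic Legendrian immersion of a neighbourhood of $\overline M$. Let $I\subset bM$ be a closed arc such that $F(I)$ lies within distance $2d$ of a point of $\pi^{-1}(L)$. Given $0<r\le r_0$, $\epsilon>0$ and a neighbourhood $U$ of $I$, there is an immersion $\widetilde F$ of the same kind, interpolating $F$, such that
\begin{align*}
\dist(\widetilde F,F)&<\epsilon\ \text{ on }\overline M\setminus U,&\dist(\widetilde F,F)&<Cr+\epsilon\ \text{ on }\overline M,\\
\tau\circ\widetilde F&>\tau\circ F-\epsilon\ \text{ on }\overline M,&\tau\circ\widetilde F&>\tau\circ F+c_*r^2-\epsilon\ \text{ on }I.
\end{align*}
\end{lemma}

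This lemma replaces \eqref{eq:gain} in the proof of Lemma \ref{lem:lift}, where we now treat the arcs one at a time. The proof of Lemma \ref{lem:crit} applies unchanged to the projected curves, since the condition $\lambda_3+\lambda_4>0$ is open, is preserved by adding positive semidefinite forms, and implies $\lambda_2>0$. Starting from (A) and (B), the induction in Sect.\ \ref{sec:proof} then proves Theorem \ref{th:super}. Initial surfaces of any bordered type are obtained by composing a small Legendrian disc with a small multiple of $\zeta$.

\begin{proof}[Proof of Lemma \ref{lem:Leg}]
Cover $\pi^{-1}(L)$ by finitely many small Darboux charts $(v,v_3)$, where $v=(v_1,v_2)$ and the contact form is $\alpha=dv_3-v_2dv_1$. We identify the contact planes with $\C^2$ by $dv$. For a point $o$ and vectors $\theta,\theta'\in\C^2$, let $\Delta$ be the Legendrian disc with $\Delta(0)=o$ and $v(\Delta(w))=v(o)+w\theta+w^2\theta'$. The form $\di\tau$ is nonzero on the contact plane. If $\theta\ne0$ lies in its kernel, then
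\[
\tau(\Delta(w))=\tau(o)+\Re(a_1w^2)+a_2|w|^2+O(|w|^3).
\]
The disc $\pi\circ\Delta$ is conformal and harmonic. So $a_2$ is a positive multiple of the trace of $\Hess\tau$ on its tangent plane, and $a_2>0$. The coefficient $a_1$ is a nonconstant affine function of $\theta'$. We can therefore choose $\theta,\theta'$ smoothly in $o$ so that $a_1=0$. For suitable $c_*$ and $r_0$ we then have $\tau(\Delta(rw))\ge\tau(o)+c_*r^2|w|^2$ and $\theta+2rw\theta'\ne0$ for all $|w|\le1$ and $r\le r_0$. Choose $d$ so that each $F(I)$ in the lemma lies well inside one chart.

\smallskip
{\em A local deformation}, following \cite[Sect.\ 3]{AFL17}. Put $v_0=v\circ F$. Its derivative $\dot v_0$ with respect to $\zeta$ has no zeros. Approximate $\theta\circ F$ and $\theta'\circ F$ on $I$ by holomorphic functions, denoted $\theta,\theta'$ again, with $\det(\dot v_0,\theta)\ne0$. Let $D\subset(U\cap\overline M)\setminus P$ be a smoothly bounded closed disc which is a thin neighbourhood of $I$ in $\overline M$, so that these properties persist on $D$. Let $G(p,w)=\Delta(rw)$ be the discs with centres $F(p)$, $p\in D$, and with these holomorphic data. They satisfy the above inequality for $\tau$ up to an arbitrarily small error.

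Choose a smoothly bounded compact domain $M'\subset\overline M\setminus I$ such that $\overline M=M'\cup D$, the sets $M'\setminus D$ and $D\setminus M'$ have disjoint closures, and $O=M'\cap D$ is a smoothly bounded closed disc. Fix $p_0\in O$.

Take $\Psi\in A^\infty(D)$ such that $\Re\Psi\le0$, with equality exactly on $I$. By Hopf's lemma, $\dot\Psi\ne0$ on $I$. Put $w_N=e^{N\Psi}$ and $v_N(p)=v(G(p,w_N(p)))$. Let $G_N:D\to Z$ be the Legendrian map with $v\circ G_N=v_N$ and $v_3(G_N(p_0))=v_3(F(p_0))$. We have $\alpha(\di_wG)=0$ everywhere and $\alpha(\di_pG)=0$ at $w=0$. So the pullback of $\alpha$ by $G(\cdot,w_N)$ is $O(|w_N|)$. Integrating it along paths transverse to $I$ shows that $G_N-G(\cdot,w_N)\to0$ uniformly on $D$. Also $v_N\to v_0$ in $A^4(O)$.

The derivative
\[
\dot v_N=\dot v_0+Nr\dot\Psi w_N(\theta+2rw_N\theta')+O(|w_N|)
\]
is bounded away from $0$ for large $N$. Indeed, where $|w_N|$ is small, its determinant with $\theta+2rw_N\theta'$ is close to $\det(\dot v_0,\theta)$. Elsewhere the middle term is large.

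\smallskip
{\em Gluing.} In the chart (C), a map near $F$ is given by three small functions $(\beta,Y,S)$, where $\beta$ is the displacement of the base point, measured by $\zeta$. The map is Legendrian if and only if $dS=Yd(\zeta+\beta)$. So the Legendrian maps $F':M'\to Z$ of class $A^4$ near $F$ are parameterised by $\beta$, $Y$ and one value of $S$. Vanishing of the periods and interpolation of $F$ impose finitely many conditions, whose differentials are independent by Runge's theorem with interpolation. The interpolating maps thus form a Banach manifold. Its tangent space at $F$ contains all triples $(\beta,\dot S,S)$ with $\beta\in A^4(M')$ and $S\in A^5(M')$ vanishing to order $k+2$ on $P$.

For such $F'$, and for $e\in A^4(D)^2$ and $e_0\in\C$, put
\[
\mathcal G(F',e,e_0)=\bigl((v\circ F'-v_0-e)|_O,\ v_3(F'(p_0))-v_3(F(p_0))-e_0\bigr)\in A^4(O)^2\times\C .
\]
An element of the target is an infinitesimal Legendrian deformation of $F|_O$, that is, a pair $(\beta,S)\in A^4(O)\times A^5(O)$. By solving the additive Cousin problem, we write it as the difference of a pair on $M'$, vanishing to high order on $P$, and a pair on $D$. Hence the differential of $\mathcal G$ at $(F,0,0)$ is onto. By the Lyusternik--Graves theorem, for large $N$ there are solutions of
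\[
\mathcal G(F',e,e_0)=\bigl((v_N-v_0)|_O,\,0\bigr)
\]
which tend to $(F,0,0)$ as $N\to\infty$.

On $O$, the map $F'$ then agrees with the Legendrian disc on $D$ whose $v$-component is $v_N+e$ and whose last coordinate at $p_0$ is $v_3(F(p_0))+e_0$. This disc is an immersion, by the lower bound on $\dot v_N$. Its last coordinate differs from that of $G_N$ by $O(\|e\|_{C^1}+|e_0|)$, uniformly in $N$. To see this, integrate by parts the only term containing a derivative of $v_N$, and use that $v_N$ is bounded.

Together the two maps form a Legendrian immersion of $\overline M$ of class $A^4$. It is close to $F$ on $M'$ and to $G(\cdot,w_N)$ on $D$. Since $|w_N|\le1$ on $D$ and $|w_N|=1$ on $I$, an application of (B) completes the proof.
\end{proof}

\end{document}
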